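\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Tt{\mathbb{T}^3}
\def\E{\mathbb{E}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\Sym{\mathrm{Sym}_0}
\def\e{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Convex integration for the Boltzmann equation]{Convex integration solutions to the Boltzmann equation: non-uniqueness below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that nonnegative weak solutions of the Boltzmann equation on $\Tt$ are not unique in $C_tL^p_{x,v}$, for any $p<2$. The result covers hard spheres and inverse power laws, large data and arbitrary time intervals. The solutions obey the local conservation laws of mass, momentum and energy. They can leave a Maxwellian equilibrium, in violation of the $H$-theorem. For hard spheres the exponent $2$ is sharp.
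\end{abstract}

\maketitle

\section{Introduction}

Our subject is the uniqueness of weak solutions to the Cauchy problem for the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q(f,f),
\end{equation}
where $f(t,x,v)\ge0$, $t\in[0,T]$ and $(x,v)\in\Omega:=\Tt\times\R^3$. The collision operator acts on the variable $v$ through Maxwell's formula
\begin{gather*}
\int Q(f,f)\phi\,dv=\iint f(v)f(v_*)\,\cL\phi(v,v_*)\,dv\,dv_*,\\
\cL\phi(v,v_*):=\frac12|z|^\gamma\int_{S^2}b(\cos\vartheta)\big(\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)\big)\,d\sigma .
\end{gather*}
Here $z=v-v_*$, $\hat z=z/|z|$, $\cos\vartheta=\hat z\cdot\sigma$ and $v',v_*'=\frac12(v+v_*)\pm\frac12|z|\sigma$. The azimuthal integration is carried out first. Throughout, $b\ge0$ and
\begin{equation}\label{eq:kernel}
-3\le\gamma\le1,\qquad 0<\int_0^\pi b(\cos\vartheta)\,\vartheta^{1+\alpha}\sin\vartheta\,d\vartheta<\infty\quad\text{for some }\alpha\in(0,1).
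\end{equation}
This includes hard spheres ($\gamma=1$, $b$ constant) and the repulsive forces $|x|^{-n}$ for all $n>2$, with or without angular cutoff.

Since $|\cL\phi|\le C|z|^{\gamma+2}\|\nabla^2\phi\|_\infty$, the collision term is controlled by the \emph{pair density} $P(f):=P(f,f)$, where
\[
P(f,g)(t,x,v,v_*):=|z|^{\gamma+2}f(t,x,v)\,g(t,x,v_*).
\]
Let $L^p_\ell$ be the space with norm $\|\jb v^\ell f\|_{L^p}$, where $\jb v=(1+|v|^2)^{1/2}$.

\begin{defi}
A \emph{weak solution} of \eqref{eq:B} is a nonnegative $f\in C([0,T];L^1_3(\Omega))$ such that $P(f)$ is integrable in $(t,x,v,v_*)$ and \eqref{eq:B} holds in the sense of distributions on $(0,T)\times\Omega$.
\end{defi}

All integrals in the weak formulation converge absolutely. Every weak solution also satisfies the local conservation laws
\begin{equation}\label{eq:cons}
\partial_t\int\psi f\,dv+\operatorname{div}_x\int v\psi f\,dv=0,\qquad \psi\in\{1,v_1,v_2,v_3,|v|^2\};
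\end{equation}
see Section \ref{sec:prop}. Our main result reads as follows.

\begin{thm}\label{thm:main}
Assume \eqref{eq:kernel}, and let $p\in[1,2)$, $\ell\ge5$, $T>0$. Let $f^{\rm in}$ be a measurable function on $\Omega$ such that
\begin{equation}\label{eq:data}
0\le f^{\rm in}\le C_n\jb v^{-n}\ \text{ for every }n,\qquad f^{\rm in}\ge c>0\ \text{ on }\Tt\times\mathcal B,
\end{equation}
for some ball $\mathcal B\subset\R^3$. Then \eqref{eq:B} has infinitely many weak solutions
\[
f\in C([0,T];L^p_\ell(\Omega))\qquad\text{with}\quad f(0)=f^{\rm in}.
\]
\end{thm}

\begin{rem}
The datum may be a global Maxwellian. This is the unique minimizer of $\mathcal H(f)=\iint f\log f$ at fixed mass, momentum and energy. For $p>1$ we thus obtain solutions of finite entropy along which $\mathcal H$ rises above its initial value. For hard spheres this cannot happen when $p\ge2$; see Theorem \ref{thm:unique}.
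\end{rem}

\subsection{Background}

Close to a Maxwellian, \eqref{eq:B} has unique global strong solutions, both with angular cutoff \cite{Uk} and without it \cite{GS}. For large data two questions arise.
\begin{enumerate}
\item[(a)] Are there solutions on arbitrary time intervals which satisfy \eqref{eq:B} and \eqref{eq:cons} in the sense of distributions?
\item[(b)] Is a weak solution determined by its datum, at least when a classical solution exists?
\end{enumerate}

The obstacle in (a) is that $Q$ is quadratic and local in $x$, whereas mass, energy and entropy give little more than an $L^1_x$ bound. DiPerna and Lions \cite{DL} avoided it by constructing renormalized solutions, and Alexandre and Villani \cite{AV} extended their theory to long-range interactions. These solutions are not known to be distributional, nor to conserve momentum and energy locally; compare \cite{LM}. For space-homogeneous solutions the obstacle is absent, and Maxwell's formula is a standard way to define weak solutions \cite{V98}.

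Concerning (b), Lions \cite{Li} proved a weak--strong uniqueness theorem for cutoff kernels. In the space-homogeneous case with hard potentials, Wennberg \cite{We} found non-unique solutions whose energy increases, while solutions that conserve energy are unique \cite{MW}. The ill-posedness result of Chen and Holmer \cite{CH} concerns the continuity of the solution map. We know of no earlier example of non-uniqueness for \eqref{eq:B} among nonnegative solutions obeying the conservation laws.

\subsection{Non-uniqueness for kinetic equations and our contribution}

Convex integration, brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS}, has reached kinetic theory only recently. The closest work is that of Gismondi, Golding and Novack \cite{GGN}, who use a Nash iteration to construct stationary solutions of the isotropic Landau equation. Non-uniqueness is also known for some collisionless models: the Vlasov--Poisson system \cite{HWX}, its forced one-dimensional version \cite{Ia}, and the Vlasov--Navier--Stokes system \cite{XL}.

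Theorem \ref{thm:main} answers (a) positively and (b) negatively, for the weak solutions defined above. It follows from a stronger statement: below $L^2$, the conservation laws are the only constraint that survives in the closure of the set of solutions. We write $\cT:=\partial_t+v\cdot\nabla_x$.

\begin{thm}[Approximation of conservative evolutions]\label{thm:h}
Let the kernel and $p,\ell,T$ be as in Theorem \ref{thm:main}. Let $\bar f\in C([0,T];L^1(\Omega))$ satisfy the bounds \eqref{eq:data} uniformly in time. Assume that $\cT\bar f\in L^1(0,T;L^1_3(\Omega))$ and that $\bar f$ satisfies \eqref{eq:cons}. Let $\e:(0,T]\to(0,\infty)$ be nondecreasing. Then there is a weak solution $f$ of \eqref{eq:B} such that
\begin{enumerate}
\item[(i)] $f\in C([0,T];L^p_\ell(\Omega))$ and $f(0)=\bar f(0)$;
\item[(ii)] $\|f(t)-\bar f(t)\|_{L^p_\ell}\le\e(t)$ for all $t\in(0,T]$.
\end{enumerate}
\end{thm}

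\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:h}]
Take $u\in C_c^\infty(\mathcal B)$, $u\not\equiv0$, orthogonal to $1$, $v$ and $|v|^2$. For small $\kappa>0$ the function
\[
\bar f_\kappa(t,x,v):=f^{\rm in}(x-tv,v)+\kappa t\,u(v)
\]
satisfies the hypotheses of Theorem \ref{thm:h}. Apply the theorem with $\kappa=2^{-n}$, for all large $n$, and with the constant function $\e=\kappa T\|u\|_{L^p_\ell}/8$. The resulting solutions are pairwise different at time $T$.
\end{proof}

\begin{rem}
Requiring $\mathcal H(f(t))\le\mathcal H(f^{\rm in})$ does not restore uniqueness. Let $f^{\rm in}=f^{\rm in}(v)$ satisfy \eqref{eq:data} and differ from the Maxwellian $\mathcal M$ with the same moments. Put $\bar f=e^{-\kappa t}f^{\rm in}+(1-e^{-\kappa t})\mathcal M$ with $\kappa>0$. By convexity, $\mathcal H(\bar f(t))<\mathcal H(f^{\rm in})$ for $t>0$. Since $\mathcal H$ is continuous on the nonnegative functions in $L^p_\ell$ for $p>1$, the same holds for $f$ when $\e$ is suitably small. Varying $\kappa$ gives infinitely many such solutions.
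\end{rem}

\subsection{Comments on the method}

The key idea comes from the work of Modena and Sattig \cite{MS} on the transport equation, which builds on \cite{BV,MSz}. Their \emph{space-time Mikado densities} are concentrated in all space directions and translate with a phase speed. The oscillating part of the quadratic interaction is absorbed by the time derivative of a small \emph{quadratic corrector}.

In a kinetic equation the phase speed can be the variable $v$ itself. If $\Phi$ is periodic and concentrated, then $\Phi(\lambda(x-tv))g(v)$ is a family of such densities, and it solves $\cT f=0$ exactly. All its members meet at $t=0$ and produce a short pulse of collisions, whose oscillating part we absorb by a quadratic corrector. Three further points are needed.

First, $Q$ is the double divergence in $v$ of a \emph{traceless} matrix field, and we take the defect of the same form. Divergence forms of $Q$ are due to Villani \cite{V99}. Tracelessness encodes conservation of energy. It also removes the sign constraint one would expect from irreversibility, because every traceless symmetric matrix is a positive combination of collision stresses.

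Second, the concentrated density has to be created and removed. We do this at times when phase mixing has made it oscillate rapidly in $v$. By spectral localization the error then conserves mass, momentum and energy exactly, and its double antidivergence is small.

Third, we concentrate in several nested stages, by means of a Riesz product. This is what gives all $p<2$.

As in \cite{BCD}, the perturbation is nonnegative up to a uniformly small term. The mean of the pulses is handled by a temporal corrector like the one in \cite{CL}.

\subsection{Sharpness and scope}

For cutoff kernels, the argument of Lions \cite{Li} applies as soon as the gain and loss terms are separately integrable. We give the short proof in Section \ref{sec:unique}.

\begin{thm}[Uniqueness in $L^2$]\label{thm:unique}
Let $0\le\gamma\le1$ and let $b$ be integrable on $S^2$. Let $f,\bar f$ be weak solutions with the same datum, and suppose that $\bar f\le C\jb v^{-7}$. If $|z|^\gamma f(v)f(v_*)$ is integrable in $(t,x,v,v_*)$, in particular if $f\in L^2(0,T;L^2_3(\Omega))$, then $f=\bar f$.
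\end{thm}

Thus for hard spheres and a Maxwellian datum, and for $\ell\ge5$, uniqueness of weak solutions in $C_tL^p_\ell$ holds if and only if $p\ge2$.

\begin{rem}
Theorem \ref{thm:unique} also shows that, for these kernels, the solutions which depart from a bounded classical one have non-integrable gain and loss terms. We do not claim that our solutions are renormalized or have finite entropy dissipation, and we prove nothing about uniqueness in the class of \cite{DL}. The Landau equation, which formally corresponds to $\alpha=1$, is not covered.
\end{rem}

\subsection{Notation}
\begin{itemize}
\item $\Tt=\R^3/\Z^3$. The norm $\|\cdot\|_1$ is the $L^1$ norm in all variables, time included.
\item $\Sym$ is the space of traceless symmetric $3\times3$ matrices, and $\cD R:=\sum_{i,j}\partial_{v_i}\partial_{v_j}R_{ij}$. For a unit vector $e$ we set $[e]:=e\otimes e-\frac13\mathrm{Id}$.
\item The \emph{spectrum} of a function is the support of its Fourier transform $\int u(v)e^{-2\pi i\xi\cdot v}dv$.
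\item We fix an integer $k$ and an exponent $K$ with
\begin{equation}\label{eq:k}
k\ge3,\qquad 3k\Big(\frac1p-\frac12\Big)>1,\qquad K:=\ell+4k+10.
\end{equation}
Constants denoted by $M,M_0,M_1$ depend only on the kernel, $p$ and $\ell$.
\end{itemize}

\section{Main proposition and proof of the theorem}\label{sec:prop}

The iteration uses the following form of the collision operator, which is established in Section \ref{sec:tools}.

\begin{lem}[Collision stress]\label{lem:S}
There are a bounded linear operator $\cS:L^1(\R^3\times\R^3)\to L^1(\R^3;\Sym)$ and a number $\nu>0$ such that $Q(f,f)=\cD\cS P(f)$ whenever $P(f)\in L^1$, and
\begin{equation}\label{eq:meanS}
\int\cS F\,dv=-\nu\iint F(v,v_*)\,[\hat z]\,dv\,dv_* .
\end{equation}
Moreover, $\cS$ commutes with translations of the velocities and with $L^1$-preserving dilations.
\end{lem}

This implies \eqref{eq:cons}. Test the equation with $\chi(t,x)\psi(v)\chi_1(v/n)$, where $\chi_1$ is a cutoff equal to $1$ near the origin. The Hessians in $v$ are uniformly bounded and converge pointwise to a multiple of the identity. Since $\cS P(f)$ is integrable and traceless, the collision term tends to zero as $n\to\infty$.

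We approximate \eqref{eq:B} by the \emph{Boltzmann-defect equation}
\begin{equation}\label{eq:defect}
\cT f=\cD\big(\cS P(f)+R\big).
\end{equation}
A \emph{subsolution} is a distributional solution $(f,R)$ of \eqref{eq:defect} with $R\in L^1((0,T)\times\Omega;\Sym)$ and $f\in C([0,T];L^p_\ell)$, such that
\begin{equation}\label{eq:tails}
0\le f\le C\jb v^{-K},\qquad f\ge c(t_0)\jb v^{-K}\ \text{ on }[t_0,T]\times\Omega\ \text{ for every }t_0>0,
\end{equation}
with positive constants which may depend on $f$.

\begin{prop}\label{prop:main}
There is a constant $M$ with the following property. For every subsolution $(f_0,R_0)$, every $\delta>0$ and every $\e$ as in Theorem \ref{thm:h}, there is a subsolution $(f_1,R_1)$ with $f_1(0)=f_0(0)$ and
\begin{subequations}
\begin{align}
\|f_1(t)-f_0(t)\|_{L^p_\ell}&\le\delta\,\e(t)\qquad\text{for }t\in(0,T],\label{eq:m1}\\
\|P(f_1)-P(f_0)\|_1&\le M\|R_0\|_1+\delta,\label{eq:m2}\\
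\|R_1\|_1&\le\delta.\label{eq:m3}
\end{align}
\end{subequations}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:h}, assuming Proposition \ref{prop:main}]
Choose $u_0\in C_c^\infty(\mathcal B)$ having the same integrals against $1,v,|v|^2$ as $\jb v^{-K}$, and set
\[
f_0:=\bar f+\chi(t)\big(\jb v^{-K}-u_0(v)\big),\qquad \chi(t):=c_1\int_0^t\e(t')\,dt'.
\]
If $c_1>0$ is small, then $f_0\ge\chi(t)\jb v^{-K}$ and $\|f_0(t)-\bar f(t)\|_{L^p_\ell}\le\e(t)/2$. By interpolation $f_0\in C([0,T];L^p_\ell)$. The function $\cT f_0$ lies in $L^1_tL^1_3$ and is orthogonal to $1,v,|v|^2$ for almost every $(t,x)$. Lemma \ref{lem:antidiv}(ii) below gives $\cT f_0=\cD\tilde R$ with an integrable, $\Sym$-valued $\tilde R$. Hence $(f_0,\tilde R-\cS P(f_0))$ is a subsolution.

Now apply the proposition repeatedly, with $\delta=2^{-n-2}$ in the step from $(f_n,R_n)$ to $(f_{n+1},R_{n+1})$. By \eqref{eq:m1}, $f_n$ converges in $C([0,T];L^p_\ell)$ to some $f\ge0$ satisfying (i) and (ii). Note that $L^p_\ell\subset L^1_3$. By \eqref{eq:m2} and \eqref{eq:m3}, $P(f_n)$ converges in $L^1$. Its limit is $P(f)$, because a subsequence of $f_n$ converges almost everywhere. Since $R_n\to0$ in $L^1$, we obtain $\cT f=\cD\cS P(f)=Q(f,f)$.
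\end{proof}

\section{Technical tools}\label{sec:tools}

\subsection{Products with fast oscillations}

We need an elementary one-sided variant of the improved H\"older inequality of \cite{MSz}.

\begin{lem}\label{lem:holder}
Let $u,w\ge0$ on $\Tt$ and let $\lambda$ be a positive integer. If $u(x)\le Au(x')$ whenever $|x-x'|\le\sqrt3/\lambda$, then
$\int u(x)w(\lambda x)\,dx\le A\int u\int w$.
\end{lem}

\begin{proof}
On each cube of side $1/\lambda$, the supremum of $u$ is at most $A$ times its average, and the average of $w(\lambda\,\cdot)$ is $\int w$.
\end{proof}

\subsection{Traceless double antidivergence}

\begin{lem}\label{lem:antidiv}
In each of the following cases $u=\cD R$ for some $R\in L^1(\R^3;\Sym)$ depending linearly on $u$.
\begin{enumerate}
\item[(i)] $u\in L^1(\R^3)$ has spectrum in $\{|\xi|\ge\Lambda\}$. Then $\|R\|_{L^1}\le C\Lambda^{-2}\|u\|_{L^1}$.
\item[(ii)] $u$ annihilates $1,v,|v|^2$, and is either a function in $L^1_3$ or a distribution supported in $\bar B_{1/2}$ and bounded on $C^{1,\alpha}(B_1)$. Then $\|R\|_{L^1}$ is bounded by a constant times the corresponding norm of $u$, and $\int R=\frac12\langle u,v\otimes v\rangle$.
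\end{enumerate}
\end{lem}

\begin{proof}
Let $\sum_{j\in\Z}\chi(2^{-j}\xi)=1$ for $\xi\neq0$, with $\chi$ smooth, radial and supported in $\{1/2\le|\xi|\le2\}$. Define the even, $\Sym$-valued kernels $N_j$ by
\[
\hat N_j(\xi)=-\frac{3}{8\pi^2|\xi|^2}\,[\xi/|\xi|]\,\chi(2^{-j}\xi).
\]
Then $\cD N_j$ has Fourier transform $\chi(2^{-j}\xi)$, and $\|\nabla^nN_j\|_{L^1}=C_n2^{(n-2)j}$. In case (i) take $R=\sum_{2^{j+1}\ge\Lambda}N_j*u$.

In case (ii) the matrix $E:=\frac12\langle u,v\otimes v\rangle$ is traceless. Fix $\chi_0\in C_c^\infty(B_{1/2})$ with integral one. Then $u':=u-\cD(E\chi_0)$ annihilates all polynomials of degree at most two. If $A$ is the norm of $u$, then
\[
|\langle u',\phi\rangle|\le CA\big(\sup\jb v^{-3}|\phi|+\|\phi\|_{C^{1,\alpha}(B_1)}\big).
\]
We estimate $\|N_j*u'\|_{L^1}$ by duality, taking $\phi=N_j*\phi_0$ with $\|\phi_0\|_\infty\le1$. For $j\ge0$ this gives the bound $CA2^{(\alpha-1)j}$. For $j<0$ we first subtract from $\phi$ its second order Taylor polynomial at the origin. As $\|\nabla^3\phi\|_\infty\le C2^j$, we get the bound $CA2^j$. Hence $R:=E\chi_0+\sum_jN_j*u'$ converges in $L^1$, and $\int R=E$. The Fourier transforms of $\cD R$ and $u$ are continuous and agree for $\xi\ne0$, so $\cD R=u$.
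\end{proof}

\subsection{The collision stress}

\begin{proof}[Proof of Lemma \ref{lem:S}]
Fix a unit vector $e$ and define a distribution $u$ by $\langle u,\phi\rangle:=\cL\phi(e/2,-e/2)$. It is supported in $\bar B_{1/2}$ and annihilates $1,v,|v|^2$. Expand $\phi$ to first order at $\pm e/2$. The azimuthal average of $\sigma-e$ is $O(\vartheta^2)$, and the remainder is $O(\vartheta^{1+\alpha})\|\phi\|_{C^{1,\alpha}(B_1)}$. By \eqref{eq:kernel}, Lemma \ref{lem:antidiv}(ii) applies, and $u=\cD\Gamma$ with $\Gamma\in L^1(\R^3;\Sym)$. The azimuthal average of $\sigma\otimes\sigma-e\otimes e$ is $-\frac32\sin^2\vartheta\,[e]$, so
\[
\int\Gamma=-\nu[e],\qquad \nu:=\frac3{16}\int_{S^2}b(\cos\vartheta)\sin^2\vartheta\,d\sigma>0 .
\]
Choose rotations $O=O(\hat z)$, measurably in $\hat z$, with $Oe=\hat z$. Put $\bar v=(v+v_*)/2$. Then
\[
\cL\phi(v,v_*)=|z|^\gamma\langle u,\phi(\bar v+|z|O\,\cdot)\rangle=|z|^{\gamma+2}\int O\Gamma(w)O^T:\nabla^2\phi(\bar v+|z|Ow)\,dw .
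\]
All the assertions follow for
\[
\cS F(w):=\iint F(v,v_*)\,|z|^{-3}\,O\,\Gamma\Big(\frac{O^T(w-\bar v)}{|z|}\Big)O^T\,dv\,dv_* .\qedhere
\]
\end{proof}

\subsection{Elementary defects}

Fix a nonzero radial Schwartz function $\psi_0\ge0$ with spectrum in the unit ball, for instance the square of a suitable real function. For $n>3$ the function $\psi_0*\jb\cdot^{-n}$ is radial, has spectrum in the unit ball and is comparable to $\jb\cdot^{-n}$. Its gradient is bounded by a multiple of the function itself. Let $\varphi$ be the multiple of $\psi_0*\jb\cdot^{-4}$ with integral one, and let $G:=\psi_0*\jb\cdot^{-K}$.

A \emph{profile} is a function $g(v)$ with compact spectrum which is bounded above and below by positive multiples of $\jb v^{-K}$. For $(s,x)\in\R\times\R^3$ let
\[
\Pi_g(s,x,v,v_*):=|z|^{\gamma+2}\varphi(x-sv)\,\varphi(x-sv_*)\,g(v)g(v_*).
\]
This is the pair density of a single freely streaming bump. Since $\varphi$ is radial,
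\begin{equation}\label{eq:Piint}
\iint\Pi_g\,dx\,ds=c_\varphi|z|^{\gamma+1}g(v)g(v_*),\qquad c_\varphi:=\int_\R(\varphi*\varphi)(se)\,ds,
\end{equation}
for any unit vector $e$. In particular $c_g:=\|\Pi_g\|_1$ is finite. We set $S_g:=\iint\cS\Pi_g\,dx\,ds$.

An \emph{elementary defect} is a field $\mathbf 1_I(t)\,a(x)^2S_g(v)$, where $I\subset(0,T)$ is a compact interval, $a$ is a strictly positive trigonometric polynomial and $g$ is a profile. Its \emph{cost} is $c_g|I|\,\|a\|_{L^2}^2$.

\begin{lem}[Decomposition]\label{lem:dec}
Let $R\in L^1((0,T)\times\Omega;\Sym)$ and $\delta>0$. There is a finite sum of elementary defects whose $L^1$ distance from $R$ is at most $\delta$ and whose total cost is at most $M_1\|R\|_1+\delta$.
\end{lem}

\begin{proof}
For a unit vector $e$ let $A:=\mathrm{Id}+e\otimes e$ and $g_e(v):=G(A^{-1}v)$. Then $\int g_e(v)g_e(v-z)\,dv=2(G*G)(A^{-1}z)$. By \eqref{eq:meanS}, \eqref{eq:Piint} and polar coordinates,
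\[
\int S_{g_e}\,dv=-c\int_{S^2}|A^{-1}\sigma|^{-\gamma-4}\,[\sigma]\,d\sigma
\]
with $c>0$. The weight here is $(1-\frac34(\sigma\cdot e)^2)^{-(\gamma+4)/2}$, a strictly increasing function of $(\sigma\cdot e)^2$. So the right-hand side equals $-c'[e]$ with $c'>0$. Multiplying $g_e$ by a constant, we may assume that $\int S_{g_e}=-[e]$. The number $c_*:=c_{g_e}$ does not depend on $e$.

For $w>0$ and $v_0\in\R^3$, the profile $g(v)=w^{-(\gamma+7)/2}g_e((v-v_0)/w)$ satisfies
\[
c_g=c_*,\qquad S_g(v)=w^{-3}S_{g_e}((v-v_0)/w).
\]
Let $V\subset\R^3$ be a cube. The integral of these fields over $v_0\in V$ tends to $-\mathbf 1_V[e]$ in $L^1$ as $w\to0$. Passing to Riemann sums, we approximate $-\mathbf 1_V[e]$ in $L^1$ by finite sums $\sum\alpha_nS_{g_n}$ with $\alpha_n>0$, $\sum\alpha_n=|V|$ and $c_{g_n}=c_*$.

If $E\in\Sym$ has orthonormal eigenvectors $e_j$ and eigenvalues $\kappa_j$, then
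\[
E=-\sum_{j=1}^3(\kappa_{\max}-\kappa_j)[e_j].
\]
The coefficients are nonnegative and their sum is $3\kappa_{\max}\le3|E|$. The indicator of a cube $X\subset\Tt$ is an $L^2$ limit of strictly positive trigonometric polynomials, namely its Fej\'er means plus small constants. It follows that $\mathbf 1_I\mathbf 1_X\mathbf 1_VE$ is an $L^1$ limit of finite sums of elementary defects whose costs converge to at most $3c_*|I||X||V||E|$. Finally, finite sums of such fields on essentially disjoint boxes are dense in $L^1$.
\end{proof}

\section{The perturbations}\label{sec:pert}

In this section and the next we remove one elementary defect.

\begin{prop}\label{prop:one}
Let $(f_0,R_0)$ be a subsolution, let $\mathbf 1_Ia^2S_g$ be an elementary defect, and let $\delta>0$. There is a subsolution $(f_1,R_1)$ with $f_1=f_0$ for $t\le\frac12\min I$ and
\begin{subequations}
\begin{align}
\sup_t\|f_1(t)-f_0(t)\|_{L^p_\ell}&\le\delta,\label{eq:o1}\\
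\|P(f_1)-P(f_0)\|_1&\le M_0\,c_g|I|\,\|a\|_{L^2}^2+\delta,\label{eq:o2}\\
\|R_1-R_0+\mathbf 1_Ia^2S_g\|_1&\le\delta.\label{eq:o3}
\end{align}
\end{subequations}
\end{prop}

The construction has four parameters, to be chosen in this order:
\[
\begin{array}{ll}
\eta\in(0,1)&\text{accuracy},\\
\Lambda\in\mathbb N&\text{separation of scales},\\
\mu\in\mathbb N&\text{concentration},\\
\omega\in\Tt&\text{displacement between consecutive pulses}.
\end{array}
\]
We write $C_0$ for constants that may depend on $T,f_0,I,a,g$ but on none of the four parameters. Constants $C$ may also depend on $\eta$. The symbol $o(1)$ stands for a quantity tending to zero as $\mu\to\infty$ with $\eta$ and $\Lambda$ fixed. We always take $\Lambda$ large in terms of $\eta$, and $\mu$ large in terms of both.

\subsection{Space-time Mikado densities}

Choose a $\Sym$-valued field $U(s,x,v)$ on $\R\times\R^3\times\R^3$ with
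\begin{equation}\label{eq:U}
\|U-\cS\Pi_g\|_1\le\eta .
\end{equation}
By density we can take for $U$ a finite sum of products of a function in $C_c^\infty(\R)$ and a Schwartz function of $(x,v)$ with compact spectrum. Fix $s_0\ge1/\eta$ such that $U=0$ for $|s|\ge s_0$. Fix $D\ge2$ such that the spectra of $g$, $a$, $a^2$ and $U(s,\cdot,\cdot)$ lie in the balls of radius $D$ about the origin.

The concentrated density is
\[
\Phi(y):=\mu^3\sum_{n\in\Z^3}\varphi(\mu(y+n)).
\]
It is an even, positive trigonometric polynomial with mean one and frequencies of length at most $\mu$. The properties of $\varphi$ give, with absolute implicit constants,
\begin{equation}\label{eq:Phi}
\Phi\lesssim\mu^3,\qquad|\nabla\Phi|\lesssim\mu\Phi,\qquad\Phi*\Phi\lesssim\Phi,\qquad\Phi(y+y')\lesssim\jb{\mu y'}^4\Phi(y).
\end{equation}
Also $\Phi(y)\lesssim\mu^3\jb{\mu y}^{-4}$ for $|y|\le1/2$, and $\beta:=\mu^{-3}\int\Phi^2$ is comparable to $1$.

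Define the amplitude $m$, the frequencies $\lambda_j$, the duration $r$ of a pulse and the times $\tau_j$, for $1\le j\le k$, by
\begin{gather*}
m:=(\beta^{k-1}\mu^{3k})^{-1/2},\qquad \lambda_1:=\lceil\Lambda^{2-k}\mu^{k/2}\rceil,\qquad\lambda_j:=(\Lambda\mu)^{j-1}\lambda_1,\\
r:=\frac1{\mu\lambda_k},\qquad\tau_j:=\frac\Lambda{\lambda_j}.
\end{gather*}
Put $\lambda_0:=1$ and $\tau_0:=\tau_1$. Writing $\approx$ for equality up to factors depending only on $k$, we have
\begin{equation}\label{eq:scales}
m\approx\mu^{-3k/2},\qquad r\approx m/\Lambda,\qquad\tau_j=(\Lambda\mu)^{k-j+1}r\ \ (j\ge1),\qquad\tau_1=o(1).
\end{equation}

For $l<j$, the function $\Phi(\lambda_l\,\cdot)$ varies by a bounded factor over distances $\sqrt3/\lambda_j$, by \eqref{eq:Phi}. For large $\mu$, the function $a^2$ varies by a factor at most $2$ over such distances. Hence Lemma \ref{lem:holder}, used $j$ times, gives
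\begin{equation}\label{eq:prod}
\int a(x)^2\prod_{l=1}^{j-1}\Phi(\lambda_lx+y_l)^{\varsigma}\;w(\lambda_jx)\,dx\le M_0\|a\|_{L^2}^2\Big(\int\Phi^\varsigma\Big)^{j-1}\int w
\end{equation}
for $1\le j\le k$, $\varsigma\in[1,2]$, any $y_l\in\Tt$ and any $w\ge0$ on $\Tt$. The same holds with $a$ replaced by $1$.

We give each scale its own variable. Let $Y=(y_0,\dots,y_k)\in(\Tt)^{k+1}$ and $\boldsymbol\lambda v:=(\lambda_0v,\dots,\lambda_kv)$. The Mikado density $F^0$, its approximate stress $H$ and the quadratic corrector $F^1$ are
\begin{align*}
F^0(Y,v)&:=m\,a(y_0)\,\Phi(y_1)\cdots\Phi(y_k)\,g(v),\\
H(t,Y,v)&:=m^2a(y_0)^2\,\Phi(y_1)^2\cdots\Phi(y_{k-1})^2\,\mu^6\sum_{n\in\Z^3}U\big(t/r,\mu(y_k+n),v\big),\\
F^1(t,Y,v)&:=\int_{-\infty}^t(\cD H)(t',Y+t'\boldsymbol\lambda v,v)\,dt'.
\end{align*}
In $\cD H$ the derivatives are taken at fixed $Y$. We set $F:=F^0+F^1$.

Let $\E_j$, $0\le j\le k$, denote the average over $y_{j+1},\dots,y_k$, so that $\E_k$ is the identity. Let $\Delta_j:=\E_j-\E_{j-1}$. The choice of $m$ gives
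\begin{equation}\label{eq:meanH}
\E_0H=a(y_0)^2\,U_1(t/r,v),\qquad U_1(s,v):=\int_{\R^3}U(s,x,v)\,dx .
\end{equation}

\subsection{Definition of the perturbations}

Fix $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Put $\zeta_j(t):=\zeta(t/\tau_j)$ for $1\le j\le k$, and $\zeta_{k+1}:=0$. Then $\zeta_j=1$ on the support of $\zeta_{j+1}$, and $\zeta_1=\dots=\zeta_k=1$ for $|t|\le s_0r$.

For $\xi\in\Tt$ let $\iota_\xi(x):=(x,\lambda_1(x-\xi),\dots,\lambda_k(x-\xi))$. The \emph{pulse} centred at time $0$ with shift $\xi$ is
\begin{equation}\label{eq:h}
h_\xi(t,x,v):=\sum_{j=1}^k\zeta_j(t)\,(\Delta_jF)\big(t,\iota_\xi(x-tv),v\big).
\end{equation}
We repeat it at the times $ir\in I$, $i\in\Z$, moving the shift along a line:
\[
h^i(t,x,v):=h_{i\omega}(t-ir,x,v).
\]
Sums over $i$ always run over these indices, of which there are at most $|I|/r+1$.

With $\bar U(v):=\int U_1(s,v)\,ds$, the temporal corrector is defined by
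\begin{align*}
W(t,v)&:=\int_0^t\Big(\sum_iU_1(t'/r-i,v)-\mathbf 1_I(t')\bar U(v)\Big)dt',\\
q(t,x,v)&:=\int_0^ta\big(x-(t-t')v\big)^2\,\partial_t\cD W(t',v)\,dt'.
\end{align*}
It satisfies $\cT q=\cD(a^2\partial_tW)$. The new density is
\[
f_1:=f_0+\sum_ih^i+q .
\]

\subsection{Estimates on the perturbations}

\begin{lem}[The correctors are small]\label{lem:corr}
We have $|F^1|\le C\Lambda^{-1}F^0$ and $|q|\le Cr\jb v^{-K}$.
\end{lem}

\begin{proof}
In the integral defining $F^1$ only the times $|t'|\le s_0r$ contribute, and for these $\mu\lambda_l|t'|\le s_0$ for all $l$. By \eqref{eq:Phi},
\[
\Phi(y_l+t'\lambda_lv)^2\le C\mu^3\jb v^4\Phi(y_l).
\]
Since $|\cD U|\le C\varphi(x)\jb v^{-K-4k}$, the last factor of $\cD H$ is bounded by $C\mu^3\jb v^{4-K-4k}\Phi(y_k)$. As $a$ is comparable to $1$ and $g$ to $\jb v^{-K}$, we get $|F^1|\le Crm\mu^{3k}F^0$. By \eqref{eq:scales}, $rm\mu^{3k}\approx r/m\approx\Lambda^{-1}$.

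Each pulse completed before time $t$ contributes $r\bar U$ to $W(t)$. The number of these is $|I\cap[0,t]|/r+O(s_0)$, and at most $2s_0+1$ pulses are in progress. So every Schwartz seminorm of $W(t,\cdot)$ is $O(r)$, uniformly in $t$. An integration by parts in $t'$ gives the bound on $q$.
\end{proof}

From now on $\Lambda$ is so large that $0\le F\le2F^0$. For $0\le j\le k$ we introduce the majorants
\[
\theta_j(t,x,v):=m\,\mathbf 1_{\{|t|\le\tau_j\}}\,\jb v^{-K}\prod_{l=1}^j\Phi\big(\lambda_l(x-tv)\big).
\]
By \eqref{eq:Phi} and \eqref{eq:prod}, with $p'$ the conjugate exponent of $p$,
\begin{equation}\label{eq:theta}
\int\theta_j\,dx\le C_0m\jb v^{-K},\qquad\theta_j\le C_0m\mu^{3j}\jb v^{-K},\qquad\|\theta_j(t)\|_{L^p_\ell}\le C_0m\mu^{3j/p'} .
\end{equation}
Summation by parts gives $\sum_j\zeta_j\Delta_j=\sum_{j=1}^k(\zeta_j-\zeta_{j+1})\E_j-\zeta_1\E_0$. Since $\zeta_j\ge\zeta_{j+1}$ and averaging preserves inequalities,
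\begin{equation}\label{eq:hbound}
-C_0\,\theta_0(t,x,v)\le h_\xi(t,x,v)\le C_0\sum_{j=1}^k\theta_j(t,x-\xi,v).
\end{equation}

\begin{lem}[Size and positivity of the new density]\label{lem:size}
For large $\mu$ and every $\omega$, the function $f_1$ belongs to $C([0,T];L^p_\ell)$, satisfies \eqref{eq:tails}, and equals $f_0$ for $t\le\frac12\min I$. Moreover $\sup_t\|f_1(t)-f_0(t)\|_{L^p_\ell}=o(1)$.
\end{lem}

\begin{proof}
The perturbation is continuous, is bounded by a multiple of $\jb v^{-K}$, and vanishes for $t\le\min I-\tau_1$. At a given time at most $3\tau_j/r$ indices $i$ satisfy $|t-ir|\le\tau_j$. By \eqref{eq:hbound} and Lemma \ref{lem:corr},
\[
f_1-f_0\ge-C(m\tau_1/r+r)\jb v^{-K}=-o(1)\jb v^{-K},
\]
because $m\tau_1/r\approx\Lambda\tau_1$. The lower bound for $f_0$ on $[\frac12\min I,T]$ then yields \eqref{eq:tails}.

By \eqref{eq:scales} and \eqref{eq:theta}, the majorants of index $j$ contribute at most $C\Lambda^{k+1}\mu^{e_j}$ to the $L^p_\ell$ norm, where
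\[
e_j=k-j+1-\frac{3k}2+\frac{3j}{p'} .
\]
This is affine in $j$. By \eqref{eq:k}, both $e_0=1-k/2$ and $e_k=1-3k(\frac1p-\frac12)$ are negative. Hence so is every $e_j$.
\end{proof}

\section{The new defect field}\label{sec:defect}

\subsection{Definition of $R_1$}

Write $H_\xi(t,x,v):=H(t,\iota_\xi(x),v)$. Norms of the quantities attached to a single pulse are taken over $t\in\R$.

\begin{lem}[Equation of a pulse]\label{lem:pulse}
There is a $\Sym$-valued field $R_\xi$ such that
\[
\cT h_\xi=\cD\big(H_\xi-a^2U_1(t/r,v)+R_\xi\big),\qquad\|R_\xi\|_1\le C\Lambda^{-1}r .
\]
\end{lem}

\begin{proof}
The argument $\iota_\xi(x-tv)=\iota_\xi(x)-t\boldsymbol\lambda v$ is annihilated by $\cT$. All the $\zeta_j$ equal $1$ on the support of $\partial_tF^1$. Therefore
\[
\cT h_\xi=\Big(\partial_tF^1-\E_0\partial_tF^1+\sum_{j=1}^k\zeta_j'\,\Delta_jF\Big)\big(t,\iota_\xi(x-tv),v\big).
\]
By the definition of $F^1$ and by \eqref{eq:meanH}, the first two terms equal $\cD(H_\xi-a^2U_1(t/r,v))$. We show that the remaining ones have high frequency in $v$.

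Expand $F=\sum_nc_n(t,v)e^{2\pi in\cdot Y}$, where $n=(n_0,\dots,n_k)$. Only modes with $|n_0|\le D$ and $|n_l|\le D\mu$ occur. Put $\kappa(n):=\sum_l\lambda_ln_l$, so that $|\kappa(n)|\le2D/r$. In the definition of $F^1$, the shift by $t'\boldsymbol\lambda v$ multiplies the mode $n$ by $e^{2\pi it'\kappa(n)\cdot v}$, and $|t'|\le s_0r$. Hence each $c_n(t,\cdot)$ has spectrum in the ball of radius $D':=D(1+2s_0)$.

The modes of $\Delta_jF$ have $n_j\neq0$ and $n_l=0$ for $l>j$. For $\Lambda\ge4D$ and large $\mu$ this gives $|\kappa(n)|\ge\lambda_j/2$. On the support of $\zeta_j'$ we have $|t|\ge\tau_j/2$, and so $|t\kappa(n)|\ge\Lambda/4$. Evaluating at $Y=\iota_\xi(x-tv)$ shifts the spectrum of $c_n(t,\cdot)$ by $-t\kappa(n)$. If $\Lambda\ge8D'$, then for each $(t,x)$ the function
\[
v\mapsto\zeta_j'(t)\,(\Delta_jF)\big(t,\iota_\xi(x-tv),v\big)
\]
therefore has spectrum outside the open ball of radius $\Lambda/8$. Its $L^1$ norm in $(t,x,v)$ is at most $C_0m$, by $0\le F\le2F^0$ and \eqref{eq:theta}. Lemma \ref{lem:antidiv}(i) provides $R_\xi$ with $\|R_\xi\|_1\le C\Lambda^{-2}m\le C\Lambda^{-1}r$.
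\end{proof}

Let $H^i$ and $R^i$ be obtained from $H_{i\omega}$ and $R_{i\omega}$ by the time shift $ir$. Adding the equations for $f_0$, the $h^i$ and $q$, we see that $(f_1,R_1)$ solves \eqref{eq:defect} with
\begin{equation}\label{eq:R1}
R_1:=R_0-\mathbf 1_Ia^2\bar U+\sum_iR^i+\Big(\sum_iH^i-\cS\big(P(f_1)-P(f_0)\big)\Big).
\end{equation}
This field is integrable and $\Sym$-valued. It remains to analyse $P(f_1)-P(f_0)$.

\subsection{Analysis of the collisions within a pulse}

Let
\[
\Psi(x):=a(x)\prod_{l=1}^{k-1}\Phi\big(\lambda_l(x-\xi)\big),\qquad y:=\lambda_k(x-\xi).
\]
The main part of the pair density of $h_\xi$ will be
\[
\Pi_\xi:=\mathbf 1_{\{|t|\le s_0r\}}\,m^2\Psi(x)^2\,\mu^6\sum_{n\in\Z^3}\Pi_g\big(t/r,\mu(y+n),v,v_*\big).
\]

\begin{lem}[Bounds on the self-interaction]\label{lem:self}
Uniformly in $\xi$,
\begin{gather}
\|\Pi_\xi\|_1\le M_0c_g\|a\|_{L^2}^2\,r,\qquad\|\cS\Pi_\xi-H_\xi\|_1\le C_0\eta\,r,\label{eq:s1}\\
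\|P(h_\xi)-\Pi_\xi\|_1\le\big(C_0\eta+C\Lambda^{-1}+o(1)\big)\,r.\label{eq:s2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:prod} with $\varsigma=2$ and the choice of $m$, every $w\ge0$ on $\R\times\R^3$ satisfies
\begin{equation}\label{eq:unfold}
\iint m^2\Psi^2\mu^6\sum_nw\big(t/r,\mu(y+n)\big)\,dx\,dt\le M_0\|a\|_{L^2}^2\,r\,\|w\|_1 .
\end{equation}
Together with \eqref{eq:U}, this gives \eqref{eq:s1}. We prove \eqref{eq:s2} in three steps.

\emph{Step 1: interactions of the majorants.} For $j'<j$, use the first bound of \eqref{eq:theta} for $\theta_j$ and the second for $\theta_{j'}$. This gives
\[
\|P(\theta_j,\theta_{j'})\|_1\le C_0\tau_jm^2\mu^{3(j-1)}\le C_0(\Lambda\mu^{-2})^{k-j+1}r=o(1)\,r .
\]
In the same way $\|P(\theta_0)\|_1\le C_0\tau_1m^2=o(1)\,r$.

For $j'=j\ge1$, bound the first $j-1$ factors $\Phi$ in one copy of $\theta_j$ by their suprema. Then \eqref{eq:prod} and $\Phi*\Phi\lesssim\Phi$ give
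\[
\int\theta_j(t,x,v)\,\theta_j(t,x,v_*)\,dx\le C_0m^2\mu^{3(j-1)}\,\Phi(\lambda_jtz)\,\jb v^{-K}\jb{v_*}^{-K}.
\]
Multiply by $|z|^{\gamma+2}$ and integrate over $v$ at fixed $z$. The resulting weight is at most a constant times $w_*(z):=|z|^{-1}\jb z^{4-K}$, which is radial, decreasing and integrable. We claim that for all $\lambda>0$
\begin{equation}\label{eq:disp}
\int w_*(z)\,\Phi(\lambda z)\,dz\le C_0\big(\mu^3\jb{\mu\lambda}^{-2}+1\big).
\end{equation}
On $\{|\lambda z|\le1/2\}$ we have $\Phi(\lambda z)\lesssim\mu^3\jb{\mu\lambda z}^{-4}$. This gives the first term, because $w_*$ is integrable and $w_*\le|z|^{-1}$. On balls of radius at least $1/2$ the average of $\Phi$ is bounded. A decomposition of $\{|\lambda z|>1/2\}$ into dyadic shells therefore gives the second term. From \eqref{eq:disp},
\[
\|P(\theta_j)(t)\|_{L^1}\le C_0\,\mu^{3(j-k)}\big(\jb{\mu\lambda_jt}^{-2}+\mu^{-3}\big)\mathbf 1_{\{|t|\le\tau_j\}} .
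\]
Since $1/(\mu\lambda_j)=(\Lambda\mu)^{k-j}r$, integration in time shows that $\|P(\theta_j)\|_1=o(1)\,r$ for $j<k$, and that
\[
\|P(\theta_k)\|_1\le C_0r,\qquad\|\mathbf 1_{\{|t|>s_0r\}}P(\theta_k)\|_1\le\big(C_0/s_0+o(1)\big)r .
\]

\emph{Step 2: reduction to the Mikado density.} By \eqref{eq:hbound}, Step 1 and $s_0\ge1/\eta$, the times $|t|>s_0r$ contribute at most $(C_0\eta+o(1))r$ to \eqref{eq:s2}. For $|t|\le s_0r$, the pulse is $F-\E_0F$ evaluated at $Y=\iota_\xi(x-tv)$. By Lemma \ref{lem:corr} it differs from
\[
\Theta:=m\,\Psi(x-tv)\,\Phi(y-\lambda_ktv)\,g(v)
\]
by at most $C\Lambda^{-1}\theta_k(t,x-\xi,v)+C_0\theta_0$. By Step 1, replacing $P(h_\xi)$ by $P(\Theta)$ at these times makes an error of at most $(C\Lambda^{-1}+o(1))r$.

\emph{Step 3: comparison of $P(\Theta)$ with $\Pi_\xi$.} Let $s=t/r$ with $|s|\le s_0$. Then $\mu\lambda_{k-1}|t|\le s_0/(\Lambda\mu)$, and \eqref{eq:Phi} gives
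\begin{equation}\label{eq:freeze}
|\Psi(x-tv)-\Psi(x)|\le C\mu^{-1}\jb v^{4k}\,\Psi(x).
\end{equation}
If $\Psi(x-tv)$ and $\Psi(x-tv_*)$ are replaced by $\Psi(x)$, then $P(\Theta)$ becomes
\[
|z|^{\gamma+2}g(v)g(v_*)\,m^2\Psi(x)^2\mu^6\sum_{n,n'}\varphi\big(\mu(y+n)-sv\big)\,\varphi\big(\mu(y+n')-sv_*\big).
\]
The terms with $n=n'$ are exactly $\Pi_\xi$. By \eqref{eq:unfold}, the other terms have $L^1$ norm at most
\[
C_0r\int_{-s_0}^{s_0}\iint|z|^{\gamma+2}g(v)g(v_*)\sum_{n\ne0}(\varphi*\varphi)(\mu n+sz)\,dv\,dv_*\,ds .
\]
The last sum is bounded uniformly in $\mu,s,z$ and tends to zero pointwise as $\mu\to\infty$. By dominated convergence this expression is $o(1)\,r$.

The same computation with all $n,n'$ included, combined with \eqref{eq:freeze}, bounds the error made in replacing $\Psi$ by
\[
C\mu^{-1}r\iint|z|^{\gamma+2}\jb v^{4k-K}\jb{v_*}^{4k-K}\,dv\,dv_*=o(1)\,r .\qedhere
\]
\end{proof}

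\subsection{Analysis of the remaining collisions}

\begin{lem}[Bound on the cross terms]\label{lem:cross}
For a suitable choice of $\omega$, depending on the other parameters,
\[
\Big\|P(f_1)-P(f_0)-\sum_iP(h^i)\Big\|_1=o(1).
\]
\end{lem}

\begin{proof}
Put $\tilde f:=f_0+q$, so that $|\tilde f|\le C\jb v^{-K}$. Lemma \ref{lem:corr} gives $\|P(\tilde f)-P(f_0)\|_1\le Cr$.

Let $\theta^i(t,x,v):=\sum_{j=0}^k\theta_j(t-ir,x,v)$. Then $|h^i|\le C_0\theta^i(t,x-i\omega,v)$. By \eqref{eq:theta} and \eqref{eq:scales},
\begin{equation}\label{eq:mass}
\sum_i\int\theta^i(t,x,v)\,dx\le C_0\,\frac{m\tau_1}r\,\jb v^{-K}\le C_0\Lambda\tau_1\jb v^{-K}.
\end{equation}
So the terms $P(\tilde f,h^i)$ and $P(h^i,\tilde f)$ have total norm at most $C\Lambda\tau_1$.

For $i\ne i'$, the map $\omega\mapsto(i-i')\omega$ preserves Lebesgue measure on $\Tt$. Hence
\[
\iint\theta^i(t,x-i\omega,v)\,\theta^{i'}(t,x-i'\omega,v_*)\,dx\,d\omega=\int\theta^i(t,x,v)\,dx\int\theta^{i'}(t,x,v_*)\,dx .
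\]
By \eqref{eq:mass}, the average over $\omega$ of $\sum_{i\ne i'}\|P(h^i,h^{i'})\|_1$ is at most $C_0(\Lambda\tau_1)^2$. Choose an $\omega$ at which this sum does not exceed its average. Since $r$ and $\Lambda\tau_1$ are $o(1)$, the lemma follows.
\end{proof}

\section{Proof of the main proposition}\label{sec:proof}

\subsection{Choice of parameters}

We first complete the proof of Proposition \ref{prop:one}. Take $\omega$ from Lemma \ref{lem:cross}. By Lemma \ref{lem:size} and \eqref{eq:R1}, the pair $(f_1,R_1)$ is a subsolution, and \eqref{eq:o1} holds for large $\mu$.

There are at most $|I|/r+1$ pulses. Lemmas \ref{lem:self} and \ref{lem:cross} therefore give
\[
\|P(f_1)-P(f_0)\|_1\le M_0c_g|I|\,\|a\|_{L^2}^2+C_0\eta+C\Lambda^{-1}+o(1).
\]
Since $\cS$ is bounded, they also bound the last bracket of \eqref{eq:R1} in $L^1$ by $C_0\eta+C\Lambda^{-1}+o(1)$. Lemma \ref{lem:pulse} gives $\sum_i\|R^i\|_1\le C\Lambda^{-1}$, and \eqref{eq:U} gives $\|\bar U-S_g\|_{L^1}\le\eta$. Thus
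\[
\|R_1-R_0+\mathbf 1_Ia^2S_g\|_1\le C_0\eta+C\Lambda^{-1}+o(1).
\]
Now choose the parameters as follows.
\begin{enumerate}
\item Fix $\eta$ so that the terms $C_0\eta$ are at most $\delta/3$. This determines $U$, $s_0$, $D$ and the constants $C$.
\item Fix $\Lambda\ge8D'$ so that $|F^1|\le F^0$ and the terms $C\Lambda^{-1}$ are at most $\delta/3$.
\item Fix $\mu$ so that the preceding lemmas apply and the terms $o(1)$ are at most $\delta/3$.
\end{enumerate}
This proves \eqref{eq:o2} and \eqref{eq:o3}, and with them Proposition \ref{prop:one}. \qed

\subsection{Removal of a general defect}

Let $(f_0,R_0)$, $\delta$ and $\e$ be as in Proposition \ref{prop:main}. By Lemma \ref{lem:dec} there are elementary defects $J_1,\dots,J_N$ with
\[
\Big\|R_0-\sum_{n=1}^NJ_n\Big\|_1\le\frac\delta2
\]
and total cost at most $M_1\|R_0\|_1+\delta/(2M_0)$. Let $t_0>0$ be half the smallest left endpoint of their time intervals.

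Apply Proposition \ref{prop:one} to $J_1,\dots,J_N$ in turn, each time to the subsolution just obtained, with tolerance $\delta\min\{1,\e(t_0)\}/(2N)$. Call the final subsolution $(f_1,R_1)$. We have $f_1=f_0$ on $[0,t_0]$, and $\e(t)\ge\e(t_0)$ for $t\ge t_0$. Summing \eqref{eq:o1} therefore gives \eqref{eq:m1}. Summing \eqref{eq:o2} gives \eqref{eq:m2} with $M=M_0M_1$. Summing \eqref{eq:o3} gives $\|R_1-R_0+\sum_nJ_n\|_1\le\delta/2$, which implies \eqref{eq:m3}. \qed

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

If $f\in L^2_tL^2_3$, then $\int\jb vf\,dv\in L^2_{t,x}$ by the Cauchy--Schwarz inequality. So $|z|^\gamma f(v)f(v_*)$ is integrable. Under this condition we can split
\[
Q(f,f)=Q^+(f)-fLf,\qquad Lf(v):=\|b\|_{L^1(S^2)}\int|z|^\gamma f(v_*)\,dv_*,
\]
and both terms are integrable on $(0,T)\times\Omega$. The same is true for $\bar f$. Hence $f$ and $\bar f$ are absolutely continuous along almost every line of free transport, and the chain rule applies.

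Put $u:=(\bar f-f)^+$ and $w:=\min\{f,\bar f\}$. The gain term $Q^+$ is monotone on nonnegative functions. On $\{u>0\}$ we have $fLf-\bar fL\bar f=-uL\bar f+fL(f-\bar f)$ and $f\le\bar f$. Therefore
\[
\cT u\le Q^+(\bar f)-Q^+(w)-uL\bar f+\bar f\,L|f-\bar f| .
\]
Every term on the right is integrable against $\jb v^2$, because $u,w\le\bar f\le C\jb v^{-7}$. Collisions conserve mass and energy, so
\[
\int\jb v^2\big(Q^+(\bar f)-Q^+(w)\big)dv=\int\jb v^2(\bar fL\bar f-wLw)\,dv=\int\jb v^2(uL\bar f+wLu)\,dv .
\]
The terms containing $uL\bar f$ cancel. Using $wLu\le\bar fL|f-\bar f|$, we find
\[
\frac d{dt}\iint\jb v^2u\le2\iint\jb v^2\,\bar f\,L|f-\bar f|\le C\iint\jb v^2|f-\bar f| .
\]
By \eqref{eq:cons}, $f$ and $\bar f$ have the same mass and energy at all times. The last integral therefore equals $2\iint\jb v^2u$. Gronwall's lemma gives $u=0$, and then $f=\bar f$. \qed

\begin{thebibliography}{99}

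\bibitem{AV} R.~Alexandre and C.~Villani, On the Boltzmann equation for long-range interactions, \emph{Comm. Pure Appl. Math.} 55 (2002), 30--70.

\bibitem{BCD} E.~Bru\'e, M.~Colombo and C.~De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, \emph{Arch. Ration. Mech. Anal.} 240 (2021), 1055--1090.

\bibitem{BV} T.~Buckmaster and V.~Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019), 101--144.

\bibitem{CH} X.~Chen and J.~Holmer, Well/ill-posedness bifurcation for the Boltzmann equation with constant collision kernel, \emph{Ann. PDE} 10 (2024).

\bibitem{CL} A.~Cheskidov and X.~Luo, Nonuniqueness of weak solutions for the transport equation at critical space regularity, \emph{Ann. PDE} 7 (2021).

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009), 1417--1436.

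\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.

\bibitem{GGN} N.~Gismondi, W.~Golding and M.~Novack, A sharp rigidity/flexibility threshold for the isotropic Landau equation, arXiv:2608.13758 (2026).

\bibitem{GS} P.~T.~Gressman and R.~M.~Strain, Global classical solutions of the Boltzmann equation without angular cut-off, \emph{J. Amer. Math. Soc.} 24 (2011), 771--847.

\bibitem{HWX} F.~Huang, J.~Wu and H.~Xiong, Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system, arXiv:2612.09784 (2026).

\bibitem{Ia} M.~Iacobelli, Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation, arXiv:2610.31629 (2026).

\bibitem{XL} X.~Li, Sharp nonuniqueness for the Vlasov--Navier--Stokes system, arXiv:2611.18554 (2026).

\bibitem{Li} P.-L.~Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, \emph{J. Math. Kyoto Univ.} 34 (1994), 391--427, 429--461.

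\bibitem{LM} P.-L.~Lions and N.~Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics II, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 195--211.

\bibitem{MW} S.~Mischler and B.~Wennberg, On the spatially homogeneous Boltzmann equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999), 467--501.

\bibitem{MS} S.~Modena and G.~Sattig, Convex integration solutions to the transport equation with full dimensional concentration, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 1075--1108.

\bibitem{MSz} S.~Modena and L.~Sz\'ekelyhidi Jr., Non-uniqueness for the transport equation with Sobolev vector fields, \emph{Ann. PDE} 4 (2018), 18.

\bibitem{Uk} S.~Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, \emph{Proc. Japan Acad.} 50 (1974), 179--184.

\bibitem{V98} C.~Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, \emph{Arch. Ration. Mech. Anal.} 143 (1998), 273--307.

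\bibitem{V99} C.~Villani, Conservative forms of Boltzmann's collision operator: Landau revisited, \emph{M2AN Math. Model. Numer. Anal.} 33 (1999), 209--227.

\bibitem{We} B.~Wennberg, An example of nonuniqueness for solutions to the homogeneous Boltzmann equation, \emph{J. Stat. Phys.} 95 (1999), 469--477.

\end{thebibliography}

\end{document}
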